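\documentclass{amsart}
\usepackage{amsthm,amssymb,mathtools}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\K}{\mathcal K}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Barely supercritical Schr\"odinger equations at the energy norm]
{Well-Posedness And Non-Uniqueness At The Energy Norm For Barely
Energy-Supercritical Schr\"odinger Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $i\partial_tu+\Delta u=|u|^{\frac4{n-2}}u\,g(|u|)$, $n\in\{3,4\}$, with data that merely have finite energy. If $g$ is a small power of $\log\log$, we prove global well-posedness and scattering in the energy space, for all data if $n=4$ and for radial data if $n=3$. If $g=\log^\gamma$ with $\gamma>\frac2{n-2}$, we construct a continuum of energy-conserving solutions with the same datum. This exponent is sharp: among solutions obeying a scale-invariant bound, uniqueness holds if and only if $\gamma\le\frac2{n-2}$.
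\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the Cauchy problem on $\R^n$, $n\in\{3,4\}$, for
\begin{equation}\label{nls}
i\partial_tu+\Delta u=f(u):=V(u)u,\qquad V(u):=|u|^{p-1}g(|u|),\qquad p:=\tfrac{n+2}{n-2},
\end{equation}
where $g$ is one of the functions
\begin{align}
g(s)&=\log^c(\log(10+s^2)),\quad c>0,\label{ll}\\
g(s)&=\log^\gamma(10+s^2),\quad\gamma>0.\label{lg}
\end{align}

The choice $g=1$ gives the energy-critical equation. Its local theory in $\dot H^1$ is due to Cazenave and Weissler \cite{CW}. Its solutions are global and scatter: see \cite{B,Tr} for radial data and \cite{CKSTT,RV} for general data. For uniqueness of its weak solutions see \cite{CHS}. For supercritical powers, the flow is unstable in the energy norm \cite{CCT} (see \cite{IMM} for waves), and for some of these powers smooth solutions blow up \cite{MRRS,BCGS}.

Tao \cite{Tw} showed, for the wave equation, that the critical theory can survive an unbounded factor $g$. For (\ref{nls}), (\ref{ll}) with $c$ small, Roy proved scattering for radial data in $\tilde H^k:=\dot H^1\cap\dot H^k$, first for $k>\frac n2$ \cite{R1} and then for $k>1$ \cite{R2}. The equation is subcritical in these spaces, and their norms are not conserved. At the level of the conserved energy it is supercritical, and the usual iteration does not even give local solutions. We ask whether the energy still determines the dynamics, and at what growth of $g$ it ceases to do so.

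Put $a:=\frac{n-2}2$, $q:=2p$, $r:=\frac{2(n+2)}n$ and
\[
F(z):=\int_0^{|z|}s^pg(s)\,ds,\qquad E(\phi):=\int\tfrac12|\nabla\phi|^2+F(\phi)\,dx.
\]
The energy space is $\E:=\{\phi\in\dot H^1:E(\phi)<\infty\}$, and $\phi_k\to\phi$ in $\E$ means $E(\phi_k-\phi)\to0$. A \emph{finite energy solution} on an interval $I$ is a weakly continuous map $u:I\to\dot H^1$ with $\sup_IE(u(t))<\infty$ that solves (\ref{nls}) in distributions. We set
\[
S_I(u):=\int_I\int\frac{|u|^q}{\log^{1/2}(10+|u|)}\,dx\,dt.
\]

\begin{thm}[Well-posedness in the energy space]\label{T1}
Let $g$ be given by (\ref{ll}) and let $u_0\in\E$. Assume either that $n=4$ and $c<\frac1{21}$, or that $n=3$, $c<\frac1{5772}$ and the data are radial.
\begin{enumerate}
\item There is a solution $u\in C(\R;\E)$ with $u(0)=u_0$. It conserves the energy, and $S_\R(u)\le C(E(u_0))$.
\item Every finite energy solution $v$ on an interval $I\ni0$ with $v(0)=u_0$ and $S_I(v)<\infty$ equals $u$.
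\item The map $(t,u_0)\mapsto u(t)$ is continuous in the topology of $\E$.
\item There are $u_\pm\in\dot H^1$ such that $\|u(t)-e^{it\Delta}u_\pm\|_{\dot H^1}\to0$ as $t\to\pm\infty$, and $\frac12\|\nabla u_\pm\|_2^2=E(u_0)$.
\end{enumerate}
\end{thm}

A finite energy solution on $[0,T]$ is \emph{of type I} if its potential obeys the scale-invariant bounds
\begin{equation}\label{typeI}
\sup_{0<t\le T}t^{1-\frac n{2\sigma}}\|V(u(t))\|_{L^\sigma}<\infty
\qquad\text{for }\sigma=\tfrac{n+2}2\text{ and }\sigma=n+2.
\end{equation}

\begin{thm}[The threshold for uniqueness]\label{T2}
Let $n\in\{3,4\}$ and let $g$ be given by (\ref{lg}).
\begin{enumerate}
\item If $\gamma\le\frac2{n-2}$, two type I solutions with the same datum coincide.
\item If $\gamma>\frac2{n-2}$, there is a radial, compactly supported $u_0\in\E$, smooth away from the origin, which is the datum of a continuum of distinct type I solutions on an interval $[0,T]$. They belong to $C([0,T];H^1\cap\E)\cap L^q([0,T]\times\R^n)$ and conserve mass and energy.
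\end{enumerate}
\end{thm}

\begin{rem}
The solutions in Theorem \ref{T2}(2) have $S_{[0,T]}<\infty$, so the conclusion of Theorem \ref{T1} is false for these $g$. For instance, the cubic equation on $\R^4$ stays well-posed in the energy space after multiplication by a small power of $\log\log$, and loses uniqueness after multiplication by $\log^{1+\eps}$.
\end{rem}

\begin{rem}
We do not treat nonradial data in Theorem \ref{T1} when $n=3$, and the ranges of $c$ are not claimed to be optimal. For (\ref{lg}) with $\gamma\le\frac2{n-2}$ we claim neither that every datum has a type I solution, nor uniqueness outside that class. Theorem \ref{T2} says nothing about blow-up from smooth data.
\end{rem}

We use the Strichartz estimates \cite{KT} freely. The symbols $P_N$, $P_{\le N}$, $P_{>N}$ denote Littlewood--Paley projections, $N\in2^{\mathbb Z}$. Let $J_M$ be convolution with a smooth, radial, compactly supported probability density at scale $1/M$. Since $F$ is convex, Jensen's inequality and Fatou's lemma give
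\begin{equation}\label{jensen}
E(J_M\phi)\le E(\phi),\qquad E(J_M\phi)\to E(\phi)\quad(M\to\infty).
\end{equation}
We also have
\begin{equation}\label{riesz}
\phi_k\rightharpoonup\phi\text{ in }\dot H^1,\quad\limsup E(\phi_k)\le E(\phi)<\infty
\quad\Longrightarrow\quad\phi_k\to\phi\text{ in }\E.
\end{equation}
Indeed both parts of $E$ are weakly lower semicontinuous, so both converge. One then applies generalized dominated convergence to $F(\phi_k-\phi)\lesssim F(\phi_k)+F(\phi)$.

The paper is arranged as follows. In Sections \ref{S2} and \ref{S3} we prove Theorem \ref{T1}. Cutting off the nonlinearity at height $M$ creates an error that is a negative power of $M$. As in Yudovich's argument for the Euler equations \cite{Y}, this suffices if the Gronwall factor is $M^{o(1)}$. For $n=3$ we get such a factor from \cite{R1}. For $n=4$ we use the following explicit form of the theorem of Ryckman and Visan, proved in Section \ref{S4}.

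\begin{prop}[Bound for a bounded factor]\label{P3}
Let $K\ge1$ and let $G\in C^1[0,\infty)$ satisfy $0\le G\le K$ and $0\le sG'(s)\le K$. Let $J$ be a compact interval and let $u\in C(J;\dot H^1(\R^4))$ solve $i\partial_tu+\Delta u=G(|u|)|u|^2u$, with $\nabla u\in L^3_{t,x}$ and $\|\nabla u\|_{L^\infty_tL^2_x}\le K$. Then, for an absolute constant $C$,
\[
\|\nabla u\|_{L^3_{t,x}}^3+\|u\|_{L^6_{t,x}}^6\le\exp(CK^{21}).
\]
\end{prop}

Its proof combines the frequency-localized interaction Morawetz inequality of \cite{CKSTT,RV,V} with a count of nested intervals in the spirit of \cite{B}.

In Section \ref{S5} we prove Theorem \ref{T2}. A datum that is of critical size at the scale $2^{-j}$ spends an energy $j^{-\gamma a}$ there. If $\gamma a\le1$, it can only do so on a set of scales of density zero, and this gives uniqueness. If $\gamma a>1$, it can do so at all scales, and the solution can follow a forward self-similar solution of the \emph{critical} equation. In Section \ref{S6} and the appendices we find an unstable one.

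The passage from self-similar instability to non-uniqueness is the program of Jia and \v Sver\'ak \cite{JS}; see \cite{ABC} for forced fluids and \cite{GHLL} for heat equations. The closest result that we know is that of Dahne and \v Sver\'ak \cite{DS}, on infinite energy solutions of the complex Ginzburg--Landau equation. Our instability is a form of the transverse instability of dark solitons \cite{KuT,RT}, known in physics also for ring solitons \cite{Th}.

\section{Stability and approximate solutions}\label{S2}

In this section and the next, $g$, $n$, $c$ and $u_0$ are as in Theorem \ref{T1}. We write $\|w\|_*:=\|w\|_{L^\infty_tL^2_x}+\|w\|_{L^r_{t,x}}$.

\begin{lem}[Stability]\label{stab}
Let $u_1,u_2:I\to\dot H^1$ be bounded and weakly continuous, with $i\partial_tu_j+\Delta u_j=f(u_j)+e_j$. Suppose that $1+S_I(u_1)+S_I(u_2)\le S$. Then, for $t_0\in I$ and $A\ge10$,
\[
\|u_1-u_2\|_*\le e^{CS\log^{2/3}A}\left(\|(u_1-u_2)(t_0)\|_2+\|e_1-e_2\|_{L^{r'}_{t,x}}+A^{-1/2}\right).
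\]
\end{lem}

\begin{proof}
We may assume that $I$ is compact and that the right side is finite. Put $w=u_1-u_2$ and $m=|u_1|+|u_2|$. Then
\[
|f(u_1)-f(u_2)|\lesssim1_{m\le A}V(m)|w|+1_{m>A}f(m).
\]
Since $(p-1)\frac{n+2}2=q$ and $\frac q{r'}-p=\frac2{n-2}\ge1$, we have
\begin{equation}\label{split}
\iint_{m\le A}V(m)^{\frac{n+2}2}\lesssim S\log^{2/3}A,\qquad
\|1_{m>A}f(m)\|_{L^{r'}_{t,x}}\lesssim SA^{-3/4}.
\end{equation}
Also $1_{m\le A}f(m)\in L^2_{t,x}$, so $\|w\|_*<\infty$ by the Strichartz estimates. Divide $I$ into $O(S\log^{2/3}A)$ intervals on which $1_{m\le A}V(m)$ is small in $L^{(n+2)/2}_{t,x}$. Since $\frac1{r'}=\frac2{n+2}+\frac1r$, the Strichartz estimate on each of them absorbs the term containing $|w|$. Iterating gives the claim.
\end{proof}

\begin{lem}[Approximate solutions]\label{app}
For $M\ge M_0(E(u_0))$ there is $u^M\in C(\R;\dot H^1)$ solving $i\partial_tu^M+\Delta u^M=f(u^M)+e^M$, such that
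\begin{gather*}
\|u^M\|_{L^q_{t,x}}^q\le\log^{1/4}M,\qquad\|u^M(0)-u_0\|_2+\|e^M\|_{L^{r'}_{t,x}}\le M^{-1/2},\\
\tfrac12\|\nabla u^M(t)\|_2^2+\int_{|u^M(t)|\le M}F(u^M(t))\le E(u_0),
\end{gather*}
and $e^{-it\Delta}u^M(t)$ converges in $\dot H^1$ as $t\to\pm\infty$.
\end{lem}

\begin{proof}
Let $n=4$. Choose a smooth nondecreasing $\chi$ with $\chi(s)\le s$, equal to $s$ on $[0,1]$ and constant on $[2,\infty)$. Replace $g$ by $G(s)=g(M\chi(s/M))\le g(s)$. The new nonlinearity has derivatives $O_M(|z|^{3-j})$ of order $j\le2$, so the local theory of \cite{CW} applies. It gives a solution $u^M$ with datum $u_0$ that conserves the truncated energy, and that is global and scatters if $\|\nabla u^M\|_{L^3_{t,x}}$ stays bounded. Proposition \ref{P3} applies with $K=C(E(u_0))g(M)$, and $\exp(CK^{21})=\log^{o(1)}M$ because $21c<1$. Finally $|e^M|\le1_{|u^M|>M}|f(u^M)|$, which is estimated as in (\ref{split}).

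Let $n=3$. We quote \cite[Theorem 3 and Proposition 4]{R1}. Radial $\tilde H^2$ data give global $\tilde H^2$ solutions of (\ref{nls}), which conserve the energy and scatter. Moreover, on a compact interval where $\|u\|_{L^\infty_t\tilde H^2}\le B$, with $B$ large,
\[
\|u\|_{L^{10}_{t,x}}^{10}\le\exp\big(C(E,\eps)\,g(B)^{5772+\eps}\big)\qquad(\eps>0).
\]
Let $u^M$ be the solution with datum $J_Mu_0$. Then $e^M=0$, $\|J_Mu_0-u_0\|_2\lesssim M^{-1}$ and $\|J_Mu_0\|_{\tilde H^2}\lesssim M$. As long as $\|u^M\|_{\tilde H^2}\le M^2$, the quoted bound is $\log^{o(1)}M$. The inequality $\|\nabla u\|_5^2\lesssim\|u\|_{10}\|\nabla^2u\|_{10/3}$ then gives
\[
\|\nabla^2f(u^M)\|_{L^{r'}_{t,x}}\lesssim g(M)\|u^M\|_{L^{10}_{t,x}}^4\|\nabla^2u^M\|_{L^r_{t,x}}.
\]
Using the Strichartz estimates on at most $\log^{1/2}M$ intervals we get $\|u^M\|_{\tilde H^2}\le M^{1+o(1)}$. By continuity these bounds hold for all time. The energy bound follows from (\ref{jensen}).
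\end{proof}

\section{Proof of Theorem \ref{T1}}\label{S3}

\noindent\textbf{Step 1: existence.} Let $M_0$ be large, $M_k=M_0^{2^k}$ and $u^k=u^{M_k}$. Since $\frac14+\frac23<1$, Lemma \ref{stab} with $A=M_k$ gives $\|u^{k+1}-u^k\|_*\le M_k^{-1/3}$. Hence there is $u$ with $u(0)=u_0$ and
\begin{equation}\label{rate}
\|u-u^k\|_*\lesssim M_k^{-1/3}.
\end{equation}
The $u^k$ are bounded in $L^\infty_t\dot H^1\subset L^\infty_tL^{p+1}_x$, so $f(u^k)\to f(u)$ in $L^1_{\rm loc}$. Thus $u$ is a finite energy solution, with $E(u(t))\le E(u_0)$ by Fatou's lemma. It is radial if $n=3$.

At each point, $|u|\le2|u^k|$ or $|u|\le2|u-u^k|$. Taking $A_k=M_k^{1/q}$ and using $r\ge3$, we get
\[
\iint_{|u|\le A_k}|u|^q\lesssim\|u^k\|_{L^q_{t,x}}^q+A_k^{q-r}\|u-u^k\|_*^r\lesssim\log^{1/4}M_k.
\]
Summing over the sets $\{A_{k-1}<|u|\le A_k\}$ gives $S_\R(u)\le C(E(u_0))$.

\medskip\noindent\textbf{Step 2: uniqueness and conservation of energy.} Part (2) follows from Lemma \ref{stab} as $A\to\infty$. In particular, the solution that Step 1 constructs from $u(t)$ at time $t$ is $u$ itself. Hence $E(u_0)\le E(u(t))$, and the energy is conserved.

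\medskip\noindent\textbf{Step 3: continuity.} Let $u_{0,k}\to u_0$ in $\E$ and $t_k\to t$. The corresponding solutions $u_k$ are bounded in $L^\infty_t\dot H^1$ and equicontinuous with values in distributions. So they are precompact in $C_{\rm loc}(\R;L^2_{\rm loc})$. Each limit is a finite energy solution with datum $u_0$ and, by Fatou's lemma, with $S_\R<\infty$. It therefore equals $u$. Thus $u_k(t_k)\rightharpoonup u(t)$. Since $E(u_k(t_k))=E(u_{0,k})\to E(u(t))$, (\ref{riesz}) proves (3) and completes (1).

\medskip\noindent\textbf{Step 4: scattering.} For fixed $N$, (\ref{rate}) shows that $J_Nu^k\to J_Nu$ in $L^\infty_t\dot H^1$. Hence $e^{-it\Delta}J_Nu(t)$ converges in $\dot H^1$ as $t\to\infty$. It follows that $e^{-it\Delta}u(t)$ has a weak limit $u_+$, and that the preceding limit is $J_Nu_+$. The function $J_Nu(t)$ is bounded in $L^\infty$ and tends to zero in $L^{p+1}$, so its potential energy tends to zero. We may thus choose $t_N$ with
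\[
E(J_Nu(t_N))\le\tfrac12\|\nabla u_+\|_2^2+N^{-1}.
\]
Let $v_N$ be the solution with $v_N(t_N)=J_Nu(t_N)$. Then $\|(v_N-u)(t_N)\|_2\lesssim N^{-1}$, and $S_\R(v_N)$ is bounded in $N$. Lemma \ref{stab} with $A=N$ gives $\|v_N(0)-u_0\|_2\to0$. Therefore
\[
\tfrac12\|\nabla u(t)\|_2^2\le E(u_0)\le\liminf E(v_N(0))\le\tfrac12\|\nabla u_+\|_2^2.
\]
So the weak convergence to $u_+$ is strong, and $E(u_0)=\frac12\|\nabla u_+\|_2^2$. Negative times are treated in the same way. \qed

\section{Proof of Proposition \ref{P3}}\label{S4}

Here $n=4$, and $f$, $F$ are defined with $G$ in place of $g$. Implicit constants are absolute. Sobolev's inequality and interpolation give
\begin{equation}\label{L6}
\|v\|_{L^6_{t,x}}^2\lesssim\|\nabla v\|_{L^\infty_tL^2_x}\|\nabla v\|_{L^3_{t,x}},
\end{equation}
so it suffices to bound $\|\nabla u\|_{L^3_{t,x}}$. For an interval $I\subset J$ let
\[
Z_N(I):=\int_I\|\nabla P_{\le N}u\|_3^3+N^3\|P_{>N}u\|_3^3\,dt.
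\]
By Bernstein's inequalities $Z_{2N}\le C_0Z_N$. Also $Z_N\to0$ as $N\to0$, and $\int_I\|\nabla u\|_3^3\le\liminf_{N\to\infty}Z_N(I)$. For a small absolute constant $\theta$, put
\[
\eps:=\theta K^{-18},\qquad\delta^2:=\theta\eps/K.
\]

\begin{lem}[Energy at the first active frequency]\label{key}
Let $N'<N$, $Z_{N'}(I)\le\theta\eps$ and $\eps\le Z_N(I)\le C_0\eps$. Then for every $t_0\in I$
\[
\|\nabla(P_{\le N}-P_{\le N'})u(t_0)\|_2+N\|P_{>N}u(t_0)\|_2\ge\delta.
\]
\end{lem}

Assume the lemma. We build a tree of pairs $(I,N')$ with $Z_{N'}(I)\le\theta\eps$. Its root is $J$, with a sufficiently small frequency. If $Z_N(I)<\eps$ for all $N>N'$, the pair is a leaf, and $\int_I\|\nabla u\|_3^3\le\eps$. Otherwise take the least $N>N'$ with $Z_N(I)\ge\eps$. Then $Z_N(I)\le C_0\eps$, so $I$ splits into $\lceil C_0/\theta\rceil$ intervals $I'$ with $Z_N(I')\le\theta\eps$. The pairs $(I',N)$ are the children.

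Consider a branch $(I_k,N_k)_{0\le k\le d}$ and fix $t_0\in I_d$. Lemma \ref{key} applies at this one time for every $k<d$. Hence
\[
d\,\delta^2\lesssim\sum_{k<d}\|\nabla(P_{\le N_{k+1}}-P_{\le N_k})u(t_0)\|_2^2+N_{k+1}^2\|P_{>N_{k+1}}u(t_0)\|_2^2\lesssim K^2.
\]
So $d\lesssim\theta^{-2}K^{21}$, and there are at most $\exp(CK^{21})$ leaves. This proves the proposition.

\subsection{Proof of Lemma \ref{key}}
The hypotheses on $G$ are invariant under dilation, so we may take $N=1$. Suppose that the conclusion fails at $t_0$. Put $h=P_{>1}u$ and $l=P_{\le1}u$. Spacetime norms are on $I\times\R^4$. By (\ref{L6}) and Bernstein's inequalities,
\begin{equation}\label{basic}
\begin{gathered}
\|h\|_{L^3_{t,x}}+\|\nabla l\|_{L^3_{t,x}}\lesssim\eps^{1/3},\qquad\|l\|_{L^6_{t,x}}^2\lesssim K\eps^{1/3},\\
\|l\|_{L^\infty_tW^{1,\infty}_x}+\|h\|_{L^\infty_tH^1_x}\lesssim K.
\end{gathered}
\end{equation}

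\noindent\textbf{Step 1: the mass of $h$.} We have $i\partial_th+\Delta h=f(h)+R$, where $R=R_1+R_2$ and
\[
R_1=f(u)-f(h)-f(l),\qquad R_2=P_{>1}f(l)-P_{\le1}(f(h)+R_1).
\]
Note that $|R_1|\lesssim K(|h|^2|l|+|h||l|^2)$, $|\nabla f(l)|\lesssim K|l|^2|\nabla l|$ and $\|f(h(t))\|_1\lesssim K^2\|h(t)\|_3^2$. So (\ref{basic}) and Bernstein's inequalities give
\begin{equation}\label{R}
\|(R_1,\ \nabla f(l),\ R_2,\ \nabla R_2,\ \nabla P_{\le1}f(u))\|_{L^{3/2}_{t,x}}\lesssim K^2\eps^{2/3}.
\end{equation}
In particular $\iint|h|(|R_1|+|R_2|)\lesssim K^2\eps$. Since $\partial_t\|h\|_2^2=2\Im\int\bar hR$,
\[
m^2:=\sup_I\|h(t)\|_2^2\lesssim\delta^2+K^2\eps\lesssim K^2\eps.
\]

\noindent\textbf{Step 2: interaction Morawetz estimate.} We claim that
\begin{equation}\label{mor}
\int_I\mathcal I\,dt\lesssim K^4\eps^{3/2},\qquad\mathcal I(t):=\iint\frac{|h(x)|^2|h(y)|^2}{|x-y|^3}\,dx\,dy.
\end{equation}
Let $\rho=|h|^2$, $\mathbf p=\Im(\bar h\nabla h)$ and $\Pi=\bar hf(h)-2F(h)$. Since $G$ is nondecreasing, $\Pi\ge0$. The local conservation laws are
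\begin{align*}
\partial_t\rho&=-2\operatorname{div}\mathbf p+2\Im(\bar hR),\\
\partial_t\mathbf p_j&=\tfrac12\partial_j\Delta\rho-2\partial_k\Re(\partial_j\bar h\,\partial_kh)-\partial_j\Pi+\Re(\bar R\partial_jh-\bar h\partial_jR).
\end{align*}
They are justified by mollification, because $h\in C_tH^1\cap L^3_tW^{1,3}$, while $f(h)$ and $R$ lie in $L^2_{t,x}$ and have gradients in $L^{3/2}_{t,x}$.

Let $\mathbf A=\frac x{|x|}*\rho$. Then $|\mathbf A|\le m^2$, and $0\le\operatorname{div}\mathbf A\lesssim mK$ by Hardy's inequality. We differentiate $\int\mathbf A\cdot\mathbf p$, which is $O(m^3K)$. As in \cite{CKSTT,RV}, the terms coming from $\operatorname{div}\mathbf p$ and $\Re(\partial_j\bar h\,\partial_kh)$ have a nonnegative sum, by Cauchy--Schwarz and the convexity of $|x|$. The term with $\Pi$ is nonnegative, and the term with $\Delta\rho$ equals $\frac32\mathcal I$. Hence
\[
\int_I\mathcal I\lesssim m^3K+mK\iint|hR|+\Big|\iint\mathbf A\cdot\Re(\bar R\nabla h-\bar h\nabla R)\Big|.
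\]
After an integration by parts, the last term is bounded by a multiple of
\[
mK\iint|h|(|R_1|+|R_2|)+m^2\iint|h||\nabla R_2|+\Big|\iint\mathbf A\cdot\Re(\bar R_1\nabla h)\Big|.
\]
To treat the final integral, put $H=F(h+l)-F(h)-F(l)-\Re(\bar hf(l))$. Distinguishing the cases $|h|\le|l|$ and $|l|\le|h|$, we find $|H|\lesssim K(|h|^3|l|+|h|^2|l|^2)$. By the chain rule,
\[
|\nabla H-\Re(\bar R_1\nabla h)|\lesssim K(|h|^3+|h||l|^2)|\nabla l|.
\]
Both right sides have integral $O(K^2\eps)$ by (\ref{basic}). Moving the derivative from $H$ to $\mathbf A$, we obtain $\int_I\mathcal I\lesssim m^3K+(mK+m^2)K^2\eps$. This is (\ref{mor}).

\medskip\noindent\textbf{Step 3: conclusion.} If $\phi_M$ is the kernel of $P_M$, then $|P_Mh|^2\lesssim|\phi_M|*\rho$ and $|\phi_M|*|\phi_M|\lesssim M|x|^{-3}$. Thus $\|P_Mh\|_4^4\lesssim M\mathcal I$. Also $\|P_Mh\|_2\lesssim K/M$. By interpolation and Bernstein's inequality,
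\[
\|h\|_{24/7}\lesssim\sum_M\min\big(M^{1/24}\mathcal I^{5/24}K^{1/6},\,M^{-1/6}K\big)\lesssim\mathcal I^{1/6}K^{1/3}.
\]
So (\ref{mor}) gives $\||\nabla|^{-1/2}f(h)\|_{L^2_tL^{4/3}_x}\lesssim\|f(h)\|_{L^2_tL^{8/7}_x}\lesssim K^4\eps^{3/4}$. Apply the endpoint Strichartz estimate to $i\partial_th+\Delta h=P_{>1}(f(h)+R_1+f(l))$. By (\ref{R}),
\[
\||\nabla|^{-1/2}h\|_{L^2_tL^4_x}\lesssim\delta+K^4\eps^{3/4}+K^2\eps^{2/3}.
\]
Since $\|h\|_3^3\lesssim\|\nabla h\|_2\||\nabla|^{-1/2}h\|_4^2$, we get
\[
\|h\|_{L^3_{t,x}}^3\lesssim K\delta^2+K^9\eps^{3/2}+K^5\eps^{4/3}\lesssim\theta^{1/3}\eps.
\]
The Strichartz estimate for $\nabla(P_{\le1}-P_{\le N'})u$, together with (\ref{R}), gives
\[
\|\nabla l\|_{L^3_{t,x}}^3\lesssim Z_{N'}(I)+\delta^3+K^6\eps^2\lesssim\theta\eps.
\]
Thus $Z_1(I)\lesssim\theta^{1/3}\eps$, which is a contradiction for small $\theta$. \qed

\section{Proof of Theorem \ref{T2}}\label{S5}

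From now on $g$ is given by (\ref{lg}). Note that $a(p-1)=2$.

\subsection{Uniqueness for $\gamma a\le1$}
Let $u$ be of type I, with datum $u_0$. By (\ref{typeI}) and $u\in L^\infty_tL^{p+1}_x$, we have $f(u)\in L^2_tL^\sigma_x$ with $\frac1\sigma=\frac12+\frac2{n+2}-\frac1n\in(\frac12,\frac12+\frac1n)$. So $u-u_0\in C_tL^2_x$, by the Strichartz estimates. For large $j$ put $N=2^j$, $l=P_{\le N}u_0$ and
\[
d_j:=N\|u_0-l\|_2+N^{-1}\|\Delta l\|_2+N^{-1/p}\|l\|_q.
\]
Bernstein's and Young's inequalities give $\sum d_j^2\lesssim\|\nabla u_0\|_2^2$. By Kronecker's lemma,
\begin{equation}\label{kron}
\sum_{j\le k}jd_j^2=o(k).
\end{equation}
The function $h=u-l$ solves $i\partial_th+\Delta h-V(u)h=V(u)l-\Delta l$, and $V(u)$ is real. Since $\frac2{n+2}+\frac1q=\frac12$, it follows that for $t\le N^{-2}$
\begin{equation}\label{mass}
\|u(t)-l\|_2\le\|u_0-l\|_2+t\|\Delta l\|_2+\|l\|_q\int_0^t\|V(u)\|_{\frac{n+2}2}\lesssim d_j/N.
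\end{equation}

Let $t\in I_j:=[N^{-2}/4,N^{-2}]$ and $0<\delta<1$. On $\Omega=\{V(u(t))>\delta N^2\}$ we have $|u|\gtrsim_\delta j^{-\gamma a/2}N^a\ge j^{-1/2}N^a$. By (\ref{mass}) and Chebyshev's inequality,
\[
N^n|\Omega|\lesssim_\delta jd_j^2+(jd_j^2)^{q/2}.
\]
We use (\ref{typeI}) with $\sigma=\frac{n+2}2$ outside $\Omega$ and with $\sigma=n+2$ on $\Omega$. This gives
\[
N^{-n}\|V(u(t))\|_n^n\lesssim\min\big(1,\ \delta^a+(N^n|\Omega|)^{\frac2{n+2}}\big).
\]
Hence for each $\eta>0$ we have $\int_{I_j}\|V(u)\|_n^2\le\eta+C_\eta jd_j^2$. By (\ref{kron}),
\begin{equation}\label{lyap}
\int_{4^{-k}}^T\|V(u(t))\|_n^2\,dt=o(k).
\end{equation}
Let $v$ be another type I solution with datum $u_0$, and let $w=u-v$. By (\ref{mass}) and the endpoint Strichartz estimate,
\[
\|w(t)\|_2^2\lesssim4^{-k}+\int_{4^{-k}}^t\|V(u)+V(v)\|_n^2\|w\|_2^2.
\]
Gronwall's lemma and (\ref{lyap}) give $\|w(t)\|_2^2\lesssim4^{-k}e^{o(k)}$. So $w=0$.

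\subsection{Similarity variables}
Let $f_*(v)=|v|^{p-1}v$. For $\mu>0$ put
\[
L=\sqrt{2\mu t}=e^{\mu\tau},\qquad y=x/L,\qquad\nu=-a-i/\mu.
\]
The function $L^\nu v(\tau,y)$ solves the critical equation if and only if
\begin{equation}\label{ss}
i\partial_\tau v+\Delta v+v-i\mu(a+y\cdot\nabla)v=f_*(v).
\end{equation}
The left side has the propagator
\[
U_\mu(\tau)\phi(y)=e^{i\tau+a\mu\tau}\big(e^{i\frac{e^{2\mu\tau}-1}{2\mu}\Delta}\phi\big)(e^{\mu\tau}y).
\]
We also allow $\mu=0$ in (\ref{ss}), with $U_0(\tau)=e^{i\tau(\Delta+1)}$. As in \cite{CW2}, we work in spaces adapted to the dispersive estimate. Let $\frac1{r_0}=\frac1n+\frac1q$, $\frac1{r_1}=\frac1n+\frac1{3q}$ and
\[
X=\dot W^{1,r_0}\cap\dot W^{1,r_1}\subset L^q\cap L^{3q},\qquad Y=\dot W^{1,r_0'}\cap\dot W^{1,r_1'}.
\]
The exponents $\beta_j=\frac n2-\frac n{r_j}$ are $\frac15,\frac25$ if $n=3$, and $\frac13,\frac79$ if $n=4$. The dispersive estimate gives
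\begin{equation}\label{disp}
\|U_\mu(\tau)\|_{Y\to X}\lesssim\sum_{j=0,1}\Big(\frac\mu{\sinh\mu\tau}\Big)^{\beta_j}\le\sum_{j=0,1}\tau^{-\beta_j}.
\end{equation}
For $\mu>0$ the first bound is integrable on $(0,\infty)$. H\"older's inequality gives
\begin{equation}\label{hold}
\big\||v_1|^{m-2}v_2\nabla v_3\big\|_\sigma\lesssim\|v_1\|_X^{m-2}\|v_2\|_X\|v_3\|_X
\quad\text{if }m\ge2,\ \tfrac m{3q}\le\tfrac1\sigma-\tfrac1n\le\tfrac mq.
\end{equation}
This applies to $\sigma=r_j'$ for all $m$ near $p$, because $\frac16<\frac1{r_j'}-\frac1n<\frac12$. It applies to $\sigma=\frac{2n}{n+2}$ for $p\le m\le p+1$. In particular $f_*:X\to Y$ is a continuous real polynomial map. The next result is proved in Section \ref{S6}.

\begin{prop}[An unstable hyperbolic profile]\label{P7}
There are $\mu>0$ and a radial stationary solution $Q\in X$ of (\ref{ss}) such that the operator
\[
(\K z)(\tau):=-i\int_0^\infty U_\mu(\sigma)Df_*(Q)z(\tau-\sigma)\,d\sigma
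\]
has the following properties.
\begin{enumerate}
\item[(a)] $I-\K$ has a bounded right inverse on $C_b(\R;X)$.
\item[(b)] There is a nonzero $z_*\in C_b((-\infty,0];X)$ with $z_*=\K z_*$.
\end{enumerate}
\end{prop}

\subsection{Non-uniqueness for $\gamma a>1$}
Fix $\mu$ and $Q$ as in Proposition \ref{P7}.

\medskip\noindent\textbf{Step 1: the datum.} By Duhamel's formula and (\ref{disp}), the limit $Q_\infty=\lim_{\tau\to\infty}U_\mu(\tau)Q$ exists in $X$, and
\[
Q=Q_\infty-i\int_0^\infty U_\mu(\sigma)f_*(Q)\,d\sigma.
\]
Since $Q_\infty$ is invariant under $U_\mu$, the function $L^\nu Q_\infty(x/L)$ is a free wave. Its value at $t=0$ is a radial distribution, homogeneous of degree $\nu$, so it equals $\kappa|x|^\nu$ for some $\kappa\in\mathbb C$. Let $\chi\in C_c^\infty(\{|x|<\frac12\})$ be radial and equal to $1$ near $0$, and define
\[
u_0(x):=\kappa\chi(x)|x|^\nu\Big(2a\log\frac1{|x|}\Big)^{-\gamma a/2}.
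\]
Near the origin $|\nabla u_0|^2+F(u_0)\lesssim|x|^{-n}\log^{-\gamma a}\frac1{|x|}$. Since $\gamma a>1$, we have $u_0\in H^1\cap\E$.

\medskip\noindent\textbf{Step 2: the equation as $\tau\to-\infty$.} Put $\alpha(\tau)=(2a\mu|\tau|)^{-\gamma a/2}$ and $u=\alpha L^\nu v(\tau,y)$. Duhamel's formula for (\ref{nls}) with datum $u_0$ becomes
\begin{equation}\label{duh}
v(\tau)=v_l(\tau)-i\int_0^\infty\frac{\alpha(\tau-\sigma)}{\alpha(\tau)}U_\mu(\sigma)f_{\tau-\sigma}(v(\tau-\sigma))\,d\sigma,
\end{equation}
where
\begin{gather*}
f_\tau(v)=G_\tau(|v|)f_*(v),\qquad G_\tau(s)=\alpha^{p-1}g(\alpha L^{-a}s),\\
v_l(\tau)=e^{\frac i{2\mu}\Delta}(\kappa|y|^\nu m_\tau),\qquad m_\tau(y)=\chi(Ly)\Big(\frac{\log L}{\log(L|y|)}\Big)^{\gamma a/2}.
\end{gather*}
We record three facts as $\tau\to-\infty$.

First, $v_l(\tau)\to Q_\infty$ in $X$. Indeed $m_\tau\to1$ in $C^\infty_{\rm loc}(\R^n\setminus\{0\})$, and $|y|^j|\nabla^jm_\tau|\lesssim_j\langle\log|y|\rangle^{\gamma a/2}$. Decompose $|y|^\nu m_\tau$ smoothly into pieces supported where $|y|\sim R$. Each contributes $O(\langle\log R\rangle^{\gamma a/2}\min(R,R^{-1})^{\beta_j})$ to the $\dot W^{1,r_j}$ norm of $v_l$. This follows from the dispersive estimate if $R\le1$, and from $\dot H^{1+\beta_j}\subset\dot W^{1,r_j}$ if $R\ge1$. So dominated convergence applies to the sum over dyadic $R$.

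Second, $f_\tau-f_*:X\to Y$ is $o(1)$ and has Lipschitz constant $o(1)$ on bounded sets. Indeed $G_\tau\to1$ in $C^2_{\rm loc}(0,\infty)$, and $s^j|G_\tau^{(j)}(s)|\lesssim\log^\gamma(10+s)$ for $j\le2$. Thus for fixed small $\eta>0$
\[
|D^j(f_\tau-f_*)(v)|\le o(1)\big(|v|^{p-j-\eta}+|v|^{p-j+\eta}\big),\qquad j\le2,
\]
and we use (\ref{hold}) with $m=p\pm\eta$.

Third, $\alpha(\tau-\sigma)/\alpha(\tau)$ lies in $(0,1]$ and tends to $1$ for each $\sigma$.

\medskip\noindent\textbf{Step 3: a family of solutions.} Let $\mathcal B=C_b((-\infty,\tau_0];X)$ and $v=Q+z$. Then (\ref{duh}) reads $(I-\K)z=\mathcal R(z)$, where
\begin{multline*}
\mathcal R(z)(\tau)=v_l(\tau)-Q_\infty\\
-i\int_0^\infty U_\mu(\sigma)\Big[\frac{\alpha(\tau-\sigma)}{\alpha(\tau)}f_{\tau-\sigma}(Q+z)-f_*(Q)-Df_*(Q)z\Big]d\sigma
\end{multline*}
and $z$ is evaluated at $\tau-\sigma$. By Step 2 and (\ref{disp}), $\|\mathcal R(0)\|_{\mathcal B}=o(1)$ as $\tau_0\to-\infty$. On the ball of radius $\rho\le1$, $\mathcal R$ has Lipschitz constant $O(\rho)+o(1)$.

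Extend elements of $\mathcal B$ as constants for $\tau\ge\tau_0$, apply (a), and restrict. Since $\K z(\tau)$ depends only on the past of $z$, this gives a right inverse $\mathcal G$ of $I-\K$ on $\mathcal B$, with norm independent of $\tau_0$. Choose $\rho$ small, then $\tau_0$ very negative. For every small real $\eps$, the equation
\[
z=\eps z_*(\cdot-\tau_0)+\mathcal G\mathcal R(z)
\]
has a solution in the ball, by contraction. Each of these gives a solution of (\ref{duh}). Since $z$ determines $\eps$, they are distinct. We obtain a continuum of solutions $u$ with datum $u_0$ on $[0,T]$, where $2\mu T=e^{2\mu\tau_0}$.

\medskip\noindent\textbf{Step 4: their properties.} We have $V(u)\lesssim L^{-2}(|v|^{p-1}+|v|^p)$, and $v$ is bounded in $L^q\cap L^{3q}$. This gives (\ref{typeI}). By (\ref{hold}),
\begin{equation}\label{endp}
\|\nabla f(u(t))\|_{\frac{2n}{n+2}}^2\lesssim\frac{\alpha^2}{L^2}\lesssim\frac1{t\,|\log t|^{\gamma a}},
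\end{equation}
which is integrable. Thus $f(u)\in L^2_t\dot W^{1,\frac{2n}{n+2}}\subset L^2_{t,x}$. The Strichartz estimates give $u\in C([0,T];H^1)\cap L^q_{t,x}$ and $\nabla u\in L^2_tL^{\frac{2n}{n-2}}_x$. Mass is conserved since $f(u)\in L^1_tL^2_x$. For the energy we use
\[
\frac d{dt}E(J_Mu)=\Re\big\langle f(J_Mu)-J_Mf(u),\ iJ_M(\Delta u-f(u))\big\rangle.
\]
Mollification is a contraction on $X$ and tends strongly to the identity. So (\ref{endp}) holds uniformly for $f(J_Mu)$. By (\ref{hold}) and dominated convergence, the first factor tends to zero in $L^2_t\dot W^{1,\frac{2n}{n+2}}$. The second factor is bounded in the dual space. Now (\ref{jensen}) gives $E(u(t))=E(u_0)$, and (\ref{riesz}) gives $u\in C([0,T];\E)$. \qed

\section{Proof of Proposition \ref{P7}}\label{S6}

Let $s=|y|$, and let $Q_{\mu,b}$ be the radial stationary solution of (\ref{ss}) defined by
\begin{equation}\label{ode}
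Q''+\Big(\frac{n-1}s-i\mu s\Big)Q'+(1-i\mu a)Q=|Q|^{p-1}Q,\qquad Q(0)=b,\quad Q'(0)=0.
\end{equation}
Identify $\mathbb C$ with $\R^2$, so that $W_{\mu,b}:=-iDf_*(Q_{\mu,b})$ is a matrix-valued function. Equation (\ref{ode}) is then a polynomial system, and we may complexify it and allow complex $b$. The next two lemmas are proved in the appendices.

\begin{lem}[Profiles]\label{LA}
Let $0<b_1<1$. For small $\mu\ge0$, and $b$ in a fixed complex neighborhood of $[0,b_1]$, the solution $Q_{\mu,b}$ is global and tends to zero at infinity. Uniformly in these parameters, $|\nabla W_{\mu,b}|\lesssim\langle y\rangle^{-9/4}$ and $|Q_{\mu,b}|^{p-1}\lesssim\langle y\rangle^{-2}$. If $\mu>0$ and $b$ is real, then $Q_{\mu,b}\in X$.
\end{lem}

\begin{lem}[An unstable standing wave]\label{LB}
There are $b_*\in(0,1)$, $\lambda_*>0$ and a nonzero Schwartz function $\zeta$ with $\lambda_*\zeta=i(\Delta+1)\zeta+W_{0,b_*}\zeta$.
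\end{lem}

Fix $b_1\in(b_*,1)$. Regard $X$ and $Y$ as real spaces and complexify them. By (\ref{disp}) we may define, for $\Re\lambda>-\beta_0\mu$,
\[
T_{\mu,b}(\lambda):=\int_0^\infty e^{-\lambda\tau}U_\mu(\tau)W_{\mu,b}\,d\tau.
\]
Let $\Sigma(\mu,b)$ be the set of $\lambda$ for which $I-T_{\mu,b}(\lambda)$ is not invertible on $X$.

\medskip\noindent\textbf{Step 1: Fredholm properties.} Let $\frac1{s_j}=\frac1{r_j'}-\frac1q$, so that $1<\frac n{s_j}\le\frac{19}9$. For $W$ vanishing at infinity, H\"older's and Sobolev's inequalities give
\[
\|W\|_{X\to Y}\lesssim\sum_j\|\nabla W\|_{s_j}\lesssim\sup\,\langle y\rangle^{11/5}|\nabla W|.
\]
Since $\frac{11}5<\frac94$, Lemma \ref{LA} shows that $W_{\mu,b}$ is approximated in norm, uniformly in $(\mu,b)$, by its smooth truncations to large balls. Hence it is norm continuous in $(\mu,b)$ and holomorphic in $b$.

If $W,W'\in C_c^\infty$ and $\tau>0$, then $W'U_\mu(\tau)W$ has a smooth compactly supported kernel. So it is compact from $X$ to $Y$, and norm continuous in $(\mu,\tau)$. By approximation, the same holds when $W,W'$ are among the $W_{\mu,b}$. Consequently $T_{\mu,b}^2$ is the Laplace transform of
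\[
k(\tau)=\int_0^\tau U_\mu(\tau-\sigma)W_{\mu,b}U_\mu(\sigma)W_{\mu,b}\,d\sigma,
\]
whose integrand is compact and norm continuous. Thus $T_{\mu,b}^2$ is compact, and $I-T_{\mu,b}$ is Fredholm of index zero. It is invertible for large $\Re\lambda$, so $\Sigma(\mu,b)$ is discrete. By Lyapunov--Schmidt reduction, the condition $\lambda\in\Sigma(\mu,b)$ is locally the vanishing of a holomorphic function of $(b,\lambda)$.

For fixed $\mu>0$, the kernel $k$ is Bochner integrable and depends continuously on $b$ in $L^1$. By the Riemann--Lebesgue lemma, the sets $\Sigma(\mu,b)\cap\{\Re\lambda\ge0\}$, $0\le b\le b_1$, lie in a fixed compact set.

\medskip\noindent\textbf{Step 2: instability for small $\mu$.} Write $T_\mu=T_{\mu,b_*}$. Lemma \ref{LB} gives $T_0(\lambda_*)\zeta=\zeta$. Take a small circle about $\lambda_*$ that lies in $\{\Re\lambda>0\}$ and misses $\Sigma(0,b_*)$. As $\mu\to0$ we have $T_\mu\to T_0$ strongly. By Step 1, (\ref{disp}) and dominated convergence, $T_\mu(T_\mu-T_0)\to0$ in norm, uniformly on the circle. We use the standard identity of collectively compact approximation,
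\[
(I-T_\mu)\big(I+T_\mu(I-T_0)^{-1}\big)=I-T_\mu(T_\mu-T_0)(I-T_0)^{-1}.
\]
It shows that $(I-T_\mu)^{-1}$ exists and is uniformly bounded on the circle for small $\mu$. If $\Sigma(\mu,b_*)$ missed the disc, the maximum principle would bound this inverse at $\lambda_*$. For small $\mu$ this contradicts $(I-T_\mu(\lambda_*))\zeta\to0$. We may therefore fix $\mu>0$ such that $\Sigma(\mu,b_*)$ meets $\{\Re\lambda>0\}$.

\medskip\noindent\textbf{Step 3: removing neutral modes.} Let $B$ be the set of $b\in[0,b_1]$ for which $\Sigma(\mu,b)$ meets $\{\Re\lambda\ge0\}$. It contains a neighborhood of $b_*$, by Rouch\'e's theorem. It omits a neighborhood of $0$, since $W_{\mu,0}=0$. Let $b_0>0$ be the infimum of the interior of $B$.

Apply the Weierstrass preparation theorem and Puiseux's theorem at the finitely many points of $\Sigma(\mu,b_0)\cap\{\Re\lambda\ge0\}$. We get an integer $m$ and finitely many functions $\lambda_j$, holomorphic near $0$, with the following property. For small $\xi$, the $\lambda_j(\xi)$ belong to $\Sigma(\mu,b_0+\xi^m)$, and if $\xi^m$ is real they include all its points with $\Re\lambda\ge0$.

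On each of the rays $\arg\xi=0,\pm\frac\pi m$, the real analytic function $\Re\lambda_j$ is, near the origin, positive, negative or identically zero. By the definition of $b_0$, all of them are negative on the rays $\arg\xi=\pm\frac\pi m$, and at least one is nonnegative for $\xi>0$.

Suppose that $\Re\lambda_j$ vanished for $\xi>0$. Schwarz reflection would give $\Re\lambda_j(\bar\xi)=-\Re\lambda_j(\xi)$, so it could not be negative on both rays $\arg\xi=\pm\frac\pi m$. Hence, for $b$ slightly larger than $b_0$, the set $\Sigma(\mu,b)$ misses $i\R$ and contains a point $\lambda$ with $\Re\lambda>0$. We take $Q=Q_{\mu,b}$ for such a $b$.

\medskip\noindent\textbf{Step 4: conclusion.} Let $T_{\mu,b}(\lambda)\zeta_1=\zeta_1\ne0$. The real or the imaginary part of $e^{\lambda\tau}\zeta_1$, in the sense of the complexification, gives (b).

For (a) we follow the usual proof of Wiener's lemma, as in \cite{Be}. Let $\Pi_\Lambda$ be a smooth Fourier cutoff in $\tau$, equal to $1$ on $|\omega|\le\Lambda$ and supported in $|\omega|\le2\Lambda$. The operator $\K^2$ is convolution with $k\in L^1$. So $\mathcal H=(I-\Pi_\Lambda)\K^2$ has norm at most $\frac12$ on $C_b(\R;X)$ for large $\Lambda$. Since $(I-\Pi_{2\Lambda})\Pi_\Lambda=0$,
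\[
(I-\K)(I+\K)(I-\Pi_{2\Lambda})(I-\mathcal H)^{-1}=I-\Pi_{2\Lambda}.
\]
The product of the symbol of $\Pi_{2\Lambda}$ with $(I-T_{\mu,b}(i\omega))^{-1}$ is smooth and compactly supported. It defines a bounded convolution operator $\mathcal L$ with $(I-\K)\mathcal L=\Pi_{2\Lambda}$. Adding the two identities and taking real parts proves (a). \qed

\section{Appendix A}

We prove Lemma \ref{LA}. For complex $b$, the function $\bar Q$ is an independent unknown solving the conjugate equation. The estimates below are then applied to both unknowns together.

Let $0\le\mu\le1$, $s\ge1$, $k=(1+\mu^2s^2/4)^{1/2}$ and $Q=e^{i\mu s^2/4}s^{-\frac{n-1}2}\psi$. Then
\[
\psi''+k^2\psi=\Big(-i\mu+\frac{(n-1)(n-3)}{4s^2}+|Q|^{p-1}\Big)\psi.
\]
Put $\varphi_1=k^{1/2}\psi$ and $\varphi_2=\varphi_1'/k$. Since $k''/k$ and $(k'/k)^2$ are $O(s^{-2})$,
\[
\varphi_2'=-k\varphi_1+k^{-1}\big(-i\mu+O(s^{-2})+|Q|^{p-1}\big)\varphi_1.
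\]
Thus $e=|\varphi_1|^2+|\varphi_2|^2$ satisfies
\begin{equation}\label{gron}
e'\le\Big(\frac\mu k+\frac C{s^2}+C|Q|^{p-1}\Big)e,\qquad\text{and}\qquad\exp\int_0^s\frac\mu k\le4k^2.
\end{equation}

First let $\mu=0$ and $b\in[0,b_1]$. Then $Q$ is real, and
\begin{equation}\label{H}
H=Q'^2+Q^2-\tfrac2{p+1}Q^{p+1}\quad\text{satisfies}\quad H'=-\tfrac{2(n-1)}sQ'^2.
\end{equation}
So $|Q|\le b$ and $H\sim Q'^2+Q^2$. If $H$ had a positive limit, the translates of $Q$ would accumulate at nonconstant periodic solutions of $P''+P=P^p$. This contradicts $\int Q'^2/s<\infty$. Hence $H\to0$, uniformly in $b$ by Dini's theorem. For $\tilde H=H+\frac{n-1}sQQ'$ we find
\[
\tilde H'=-\tfrac{n-1}s(Q'^2+Q^2-Q^{p+1})+O(H/s^2)=-\tfrac{n-1+o(1)}s\tilde H.
\]
So $H\lesssim s^{-(n-2)}$ and $|Q|^{p-1}\lesssim s^{-2}$. By (\ref{gron}), $e\le D$ on $[1,\infty)$, with $D$ independent of $b$.

Now fix $s_0$ large in terms of $D$. For small $\mu$ and $b$ near $[0,b_1]$, continuous dependence gives $e(s_0)\le2D$. As long as $e\le16Dk^2$, we have
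\begin{equation}\label{Qb}
|Q|\lesssim k^{1/2}s^{-\frac{n-1}2}\lesssim s^{-a},\qquad|Q'|\lesssim k^{3/2}s^{-\frac{n-1}2}.
\end{equation}
Then $|Q|^{p-1}\lesssim s^{-2}$, and (\ref{gron}) improves the bound to $e\le12Dk^2$. So $Q$ is global and obeys (\ref{Qb}). For $s\le1/\mu$ this already gives $|\nabla W|\lesssim|Q|^{p-2}|Q'|\lesssim s^{-3}$.

For $s\ge1/\mu$ we have $|Q|\lesssim\mu^{1/2}s^{-a}$ and $|Q'|\lesssim\mu^{3/2}s^{2-n/2}$. The function $R=Q'-\nu Q/s$ solves
\[
R'=\Big(i\mu s-\frac{n-1+\nu}s\Big)R+\Big(|Q|^{p-1}-\frac{\nu(n-2+\nu)}{s^2}\Big)Q.
\]
As $\Re(n-1+\nu)=\frac n2$, we get $(s^{n/2}|R|)'\lesssim\mu^{-3/2}s^{-1}$. At $s=1/\mu$ we have $s^{n/2}|R|\lesssim\mu^{-1/2}$. Therefore $|Q'|\lesssim\mu^{-3/2}s^{-n/2}\log s$, and $Q\in X$ because $r_j>2$. The geometric mean of the two bounds on $Q'$, with weights $\frac13$ and $\frac23$, gives $|Q'|\lesssim\mu^{-1/2}s^{\frac23-\frac n2}\log s$. Since $p\ge3$, it follows that $|Q|^{p-2}|Q'|\lesssim s^{-7/3}\log s$, uniformly in $\mu$. \qed

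\section{Appendix B}

We prove Lemma \ref{LB}. Write $Q=Q_{0,b}$ with $0\le b<1$. We seek $\zeta=s^{-\frac{n-1}2}w(s)Y_\ell$, where $Y_\ell$ is a real spherical harmonic of degree $\ell$. With $c_\ell=(\ell+a)^2-\frac14$, the equation is
\begin{equation}\label{eig}
-w''-w+c_\ell s^{-2}w+Q^{p-1}(p\,\Re w+i\,\Im w)=i\lambda w.
\end{equation}
At $\lambda=0$ it splits into two real equations
\[
w_\pm''+w_\pm=P_\pm w_\pm,\qquad P_+=c_\ell s^{-2}+pQ^{p-1},\quad P_-=c_\ell s^{-2}+Q^{p-1}.
\]
Let $w_\pm\sim s^{\ell+\frac{n-1}2}$ be the solutions that are regular at $0$. Write $w_\pm=\rho_\pm\sin\vartheta_\pm$ and $w_\pm'=\rho_\pm\cos\vartheta_\pm$, with $\vartheta_\pm(0+)=0$. Then
\begin{equation}\label{pruf}
\vartheta_\pm'=1-P_\pm\sin^2\vartheta_\pm.
\end{equation}
Since $P_\pm=O(s^{-2})$, the limits $\delta_\pm=\lim(\vartheta_\pm-s)$ and $A_\pm=\lim\rho_\pm>0$ at infinity exist and are continuous in $b$. Clearly $\delta_+=\delta_-$ at $b=0$.

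\medskip\noindent\textbf{Step 1: $\delta_--\delta_+\ge\pi$ for some $b$ and $\ell$.} Fix $H_0\in(0,\frac{p-1}{p+1})$. For $b$ near $1$, choose $s_b$ at which the function $H$ of (\ref{H}) equals $H_0$. Since $Q_{0,1}\equiv1$, we have $s_b\to\infty$ as $b\to1$. Along a sequence, $Q(s_b+\cdot)$ converges locally uniformly to a periodic, sign-changing solution of $P''+P=P^p$.

Let $e_-$ and $e_+$ be the lowest periodic eigenvalues of $-\partial^2-1+P^{p-1}$ and $-\partial^2-1+pP^{p-1}$. Then $e_-<e_+$. Also $e_-<0$, because $P$ is a sign-changing eigenfunction of the first operator with eigenvalue $0$. Choose $\omega>0$ with $e_-<-\omega^2<e_+$, and put $\ell=\lfloor\omega s_b\rfloor$. After translation by $s_b$, the equations for $w_-$ and $w_+$ converge locally uniformly to
\[
w''+w=(\omega^2+P^{p-1})w\qquad\text{and}\qquad w''+w=(\omega^2+pP^{p-1})w.
\]
By Floquet theory the first is oscillatory, and the second has a positive solution. Fix an interval $[0,Z]$ in whose interior a solution of the first has five zeros. For $b$ close to $1$ in our sequence, Sturm's separation theorem shows that $w_-$ has at least four zeros in $[s_b,s_b+Z]$, and that $w_+$ has at most one.

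Across this interval $\vartheta_-$ therefore gains at least $3\pi$, and $\vartheta_+$ at most $2\pi$. Since $P_-\le P_+$, we have $\vartheta_-\ge\vartheta_+$ at $s_b$. Thus $\vartheta_-\ge\vartheta_++\pi$ at $s_b+Z$, and this persists by comparison in (\ref{pruf}). This proves the claim. We keep this $\ell$. By continuity, $\delta_--\delta_+=\pi$ at some $b'\in(0,1)$.

\medskip\noindent\textbf{Step 2: the eigenvalue.} For small $\lambda\ge0$ let $\xi=\sqrt{1+i\lambda}$, so that $\Im\xi>0$ if $\lambda>0$. For $d\in\{1,i\}$, the Volterra equation
\[
j_d(s)=d\,e^{i\xi s}+\int_s^\infty\frac{\sin\xi(s'-s)}\xi\big(P_+\Re j_d+iP_-\Im j_d\big)(s')\,ds'
\]
is solved by iteration in the norm $\sup_{s\ge1}e^{s\Im\xi}|j_d(s)|$. Its solution satisfies (\ref{eig}), and its Cauchy data at $s=1$ are continuous in $(\lambda,b)$ up to $\lambda=0$. Equation (\ref{eig}) also has two regular solutions, asymptotic to $d\,s^{\ell+\frac{n-1}2}$ at $0$. Let $D(\lambda,b)$ be the real $4\times4$ determinant of the Cauchy data of these four solutions. It is continuous, and independent of $s$.

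At $\lambda=0$ the four solutions behave at infinity like
\[
A_+\sin(s+\delta_+),\qquad iA_-\sin(s+\delta_-),\qquad e^{is},\qquad ie^{is}.
\]
Hence, up to a fixed sign,
\[
D(0,b)=A_+A_-\cos(\delta_--\delta_+).
\]
So $D(0,0)$ and $D(0,b')$ have opposite signs. For a small $\lambda_*>0$ there is therefore $b_*\in(0,b')$ with $D(\lambda_*,b_*)=0$. Then a nonzero regular solution of (\ref{eig}) is a real combination of $j_1$ and $j_i$, and so decays exponentially. By elliptic regularity the corresponding $\zeta$ is a Schwartz function. \qed

\end{document}
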